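\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb}
\setkomafont{section}{\mdseries\scshape\Large}
\setkomafont{title}{\mdseries\scshape}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathfrak G}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\QED}{\par\hfill\textsc{Q.E.D.}}
\begin{document}
\title{Proof that the Hasse principle fails for almost all locally soluble equations $ax^n+by^n+cz^n=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In \textit{Theorematum quorundam arithmeticorum demonstrationes} Euler showed by descent that $x^4+y^4$, $x^4+2y^4$ and several families of similar forms are never squares, apart from evident exceptions. One would like to know how typical such insolubility is. The natural place to ask is the equation
\begin{equation}\label{F}
ax^n+by^n+cz^n=0
\end{equation}
with arbitrary coefficients. Call it \emph{soluble} if it has a nonzero rational solution, and \emph{locally soluble} if it has a nonzero solution over $\mathbb R$ and over every $\Q_p$. For $n=2$ the two notions agree, by Legendre's theorem. Selmer's equation $3x^3+4y^3+5z^3=0$ shows that they can differ. I shall prove that \emph{for every $n\ge3$, the proportion of locally soluble equations \eqref{F} that are soluble is zero.}

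Let $N_n(B)$ and $N_n^{\rm loc}(B)$ count the soluble and the locally soluble equations with integers $0<|a|,|b|,|c|\le B$. Write $\langle\,\cdot\,\rangle$ for the mean over $r\in(\Z/n\Z)^\times$, and put $d(r)=\gcd(r-1,n)$ and $\alpha=\langle1/d\rangle$. Koymans, Paterson, Santens and Shute (\textit{Local solubility of generalised Fermat equations}, 2025) proved
\begin{equation}\label{loc}
N_n^{\rm loc}(B)\sim C_nB^3(\log B)^{3\alpha-3},\qquad C_n>0.
\end{equation}
An upper bound of this order is due to Browning and Dietmann (\textit{Solubility of Fermat equations}, 2009), and I know of no better unconditional bound for $N_n(B)$ in the literature. Assuming the $abc$ conjecture, Dietmann and Marmon (\textit{Random Thue and Fermat equations}, Acta Arith.\ 167) obtained the statement above for $n\ge6$. Kraus (Acta Arith.\ 174) studied the much weaker conjecture that each odd prime exponent has infinitely many counterexamples to the Hasse principle, and proved it for $n\le19$. For hyperelliptic curves, Bhargava (arXiv:1308.0395) and Poonen and Stoll (Ann.\ of Math.\ 180) determined the rational points for a proportion of curves that tends to $1$ as the genus grows. Here the genus is fixed and no conjecture is assumed.

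The proof is again a descent, through a nilpotent covering of the line branched at three points. The fields that arise from one equation are too large for Chebotarev's theorem to be of use. So I compare many equations that differ only in a few prime factors of $a$ and $b$. If all are soluble, their fields together contain one that is ramified only at these few primes and a fixed finite set, and in it every other prime factor of $abc$ has a prescribed Frobenius class. This is too improbable to happen often. The idea of comparing twists over a product of sets of primes comes from A.~Smith (\textit{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, 2017), and has its roots in R\'edei's triple symbol. The arithmetic of the coverings has been studied by Ihara, Deligne, Ellenberg and Wickelgren, among others.

Five lemmas come first. Throughout, $n\ge3$ is fixed, $B$ is large, $L=\log\log B$, and $\varepsilon>0$ is small. The letters $p,q$ denote primes, $\omega$ counts distinct prime factors, and $\GG=\Gal(\overline\Q/\Q)$. Implied constants may depend on all fixed parameters, but on the parameter $R$ only where indicated. A quantity is \emph{negligible} if it is $O(B^3(\log B)^{-3})$.

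\section*{Lemma 1}
Fix $K\ge2$. For each $p$ let $w_p$ be a function of $(a,b,c)$ modulo $p$ with values in $[0,K]$, equal to $1$ when $p\nmid abc$, and let $\overline w_p$ be its mean. Put $B_1=B^{1/L^2}$. Then
\[
\sum_{0<|a|,|b|,|c|\le B}\ \prod_pw_p(a,b,c)\ll B^3(\log B)^\varepsilon\prod_{p\le B_1}\overline w_p+B^3(\log B)^{-4}.
\]

\section*{Proof}
If $h_p\ge0$, the mean of $\prod_{p\mid abc}(1+h_p)$ over our triples is at most $\prod_{p\le B}(1+h_p/p)^3$. Let $\omega'$ be the number of primes above $B_1$ dividing $abc$. For fixed $A>1$ it follows that $K^{\omega(abc)}A^{\omega'}$ has mean $\ll(\log B)^{3K}L^{O_A(1)}$. Taking $A$ large, we see that the triples with $K^{\omega'}>(\log B)^\varepsilon$ contribute $O(B^3(\log B)^{-4})$.

It remains to find the mean of $\prod_{p\le B_1}w_p$. Put $u_p=w_p-1$ and expand the product as $\sum_su_s$, where $s$ is squarefree and $u_s=\prod_{p\mid s}u_p$. The terms with $\omega(s)>J$ total at most $2^{-J}(1+2K)^{\omega(abc)}$ in absolute value. This has mean $O((\log B)^{-5})$ if $J$ is a large constant times $L$, and the same bound holds for the corresponding terms of $\sum_s\prod_{p\mid s}\overline u_p$. In the other terms $s\le B_1^J=B^{o(1)}$, and $u_s$ has mean $\prod_{p\mid s}\overline u_p+O(K^Js/B)$. So the required mean is $\prod_{p\le B_1}\overline w_p+O((\log B)^{-5})$.\QED

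\section*{Lemma 2}
Let $G$ be a group with lower central series $G=G_1\supset G_2\supset\dots\supset G_{m+1}=1$. Put $V=\{0,\dots,R\}^m$ and $V^*=\{1,\dots,R\}^m$. A \emph{face} of codimension $j$ is a subset of $V$ obtained by fixing $j$ coordinates. For $g\in G$ and $E\subset V$, let $g^E\in G^V$ equal $g$ on $E$ and $1$ elsewhere.

Let $P$ be generated by the $g^E$ with $g\in G$ and $E$ a face of codimension at most $1$. Let $P_0$ be generated by the $g^E$ with $E$ a face of any codimension $j$ and $g\in G_{j+1}$. Then $P_0$ is a normal subgroup of $P$ containing the diagonal, and the only element of $P_0$ supported in $V^*$ is $1$.

\section*{Proof}
These are variants of the cube groups of Host and Kra (Ann.\ of Math.\ 161). The identity $[g^E,h^{E'}]=[g,h]^{E\cap E'}$ shows that $P_0$ is contained in $P$ and is normal in it. The case $j=0$ gives the diagonal.

Call a face \emph{upper} if none of its fixed coordinates is $0$. If the $i$th coordinate is free in $E$, then $g^E=\prod_{s=0}^Rg^{E\cap\{v_i=s\}}$. Solving for the factor $s=0$ shows, by induction, that upper faces suffice to generate $P_0$. Let $P_j$ be generated by those generators of $P_0$ whose faces are upper of codimension at least $j$. Then $P_m=1$. By the commutator identity each $P_j$ is normal in $P_0$, and generators on distinct upper faces of codimension $j$ commute modulo $P_{j+1}$. So every $x\in P_j$ has the form $\bigl(\prod_Eg_E^E\bigr)x'$ with $x'\in P_{j+1}$, where $E$ runs over the upper faces of codimension $j$.

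Let $v_E$ be the point of $E$ whose free coordinates are $0$. It lies in no other upper face of codimension at least $j$, so $g_E=x(v_E)$. For $j<m$ we have $v_E\notin V^*$. Thus an element of $P_j$ supported in $V^*$ lies in $P_{j+1}$, and finally in $P_m$.\QED

\section*{Remark}
Fix $m\ge2$. From now on $G$ is the largest quotient of class at most $m$ of
\[
\langle\sigma_0,\sigma_1,\sigma_\infty\mid\sigma_0^n=\sigma_1^n=\sigma_\infty^n=\sigma_0\sigma_1\sigma_\infty=1\rangle,
\]
and $Z$ is its central subgroup $G_m$. The group $G$ is finite, and each $G_j/G_{j+1}$ is killed by $n$. By Riemann's existence theorem $G=\Gal(\Omega/\overline\Q(t))$, where $\Omega$ is the largest extension of class at most $m$ that is unramified outside $0,1,\infty$ and has ramification indices dividing $n$. The $\sigma_i$ generate inertia groups, and the fixed field of $G_2$ is generated by $t^{1/n}$ and $(1-t)^{1/n}$.

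The field $\Omega$ is Galois over $\Q(t)$. For $\lambda\in\Q\setminus\{0,1\}$, the stabiliser of a place of $\Omega$ above $t=\lambda$ gives a section of $\Gal(\Omega/\Q(t))\to\GG$. Use one such section to write $\Gal(\Omega/\Q(t))=G\rtimes\GG$, and let $\GG_k=\Gal(\overline\Q/k)$ be the kernel of the action on $G$. Passing to the finite quotient $\Pi=G\rtimes\Gal(k/\Q)$, we get from every $\lambda$ a homomorphism
\[
\varphi_\lambda:\GG\to\Pi
\]
lifting $\GG\to\Gal(k/\Q)$. A change of place conjugates it by an element of $G$.

Let $\chi$ be the cyclotomic character modulo $n$. An element of $\Pi$ above $\tau$ takes $\sigma_i$ to a $G$-conjugate of $\sigma_i^{\chi(\tau)}$. It therefore acts on $G_j/G_{j+1}$ by $\chi(\tau)^j$, and $k$ contains $\mu_n$. The number of elements of $Z$ that it fixes is $f(\chi(\tau))$, where
\[
f(r)=\#\{g\in Z:g^{r^m}=g\}.
\]
For each $p$ we fix a decomposition group $D_p\subset\GG$, its inertia group $I_p$, and an element $\iota_p\in I_p$ generating the tame quotient.

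\section*{Lemma 3}
Put $t_0=t$, $t_1=1-t$, $t_\infty=1/t$. There is a finite set $S$, containing the primes that divide $n$ or ramify in $k$, such that for $p\notin S$ and all $\lambda$ the following hold.
\begin{itemize}
\item[(a)] If $n$ divides $v_p(\lambda)$ and $v_p(1-\lambda)$, then $\varphi_\lambda(I_p)=1$.
\item[(b)] If $v_p(t_i(\lambda))$ is positive and $\equiv1\pmod n$, then $\varphi_\lambda(I_p)$ is $G$-conjugate to $\langle\sigma_i\rangle$. Moreover, the $G$-conjugacy class of $\varphi_\lambda|D_p$ depends only on $i$ and on the class of $t_i(\lambda)$ in $\Q_p^\times/\Q_p^{\times n}$.
\end{itemize}

\section*{Proof}
This is the usual description of the specialisations of a covering; compare Beckmann (J.\ reine angew.\ Math.\ 419). If no $t_i(\lambda)$ has positive valuation, $\varphi_\lambda$ is unramified at $p\notin S$ by the Chevalley--Weil theorem.

Embed $\Omega$ in $\overline\Q((u))$, where $u^n=t_i$. The action of $\GG$ on coefficients gives a homomorphism $s_i:\GG\to\Pi$, and the substitutions $u\mapsto\zeta u$ identify $\mu_n$ with a conjugate of $\langle\sigma_i\rangle$. Choose finitely many generators for the ring of functions in $\Omega$ that are regular away from $0,1,\infty$. By Eisenstein's theorem we may enlarge $S$ so that their coefficients are $S$-integers of a number field. We also take $s_i$ to be unramified outside $S$.

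If $v_p(t_i(\lambda))>0$, these series converge $p$-adically at $u=t_i(\lambda)^{1/n}$ and define a place above $\lambda$. For this place $\varphi_\lambda(g)=\kappa(g)s_i(g)$ on $D_p$, where $\kappa(g)=g(u)/u$ is the Kummer cocycle. Both assertions follow.\QED

\section*{Corollary}
Given a solution of \eqref{F} with $xyz\ne0$, put
\[
\lambda=-\frac{ax^n}{cz^n},\qquad\text{so that}\qquad1-\lambda=-\frac{by^n}{cz^n}.
\]
Let $p\notin S$. If $p\nmid abc$, then (a) applies. If $p$ divides $abc$ exactly once, then (b) applies, with $i=0,1,\infty$ according as $p$ divides $a,b,c$. Indeed, $v_p(\lambda)$ and $v_p(1-\lambda)$ are known modulo $n$, and either they are equal and negative, or one is zero and the other nonnegative.

For each triple $(a,b,c)$ having such a solution we fix one solution and one place, and so one homomorphism $\varphi$.

\section*{Remark}
Let $k'$ be the largest abelian extension of $k$ of exponent dividing $|G|$ that is unramified at the finite primes outside $S$. It is finite and Galois over $\Q$. Fix a finite set $T\subset\GG$ that maps onto $\Gal(k'/\Q)$. Put $U=\exp(L^2)$, let $U^2\le Y\le B^2$, and put $W=Y^{L^2}$.

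A \emph{base} is a triple $(a_0,b_0,c)$ of nonzero integers of absolute value at most $B$ such that $M=|a_0b_0c|$ satisfies $\omega(M)\le10L$, and $p^2\nmid M$ for $p>U$. To it we attach
\[
F=\prod_{p\mid M,\ p>W}f(p)\le(\log B)^{O(1)}.
\]
An \emph{extension} of the base is a list $a_1,b_1,\dots,a_m,b_m$ of distinct primes in $(U,2Y]$ not dividing $M$. It stands for the equation with coefficients
\[
a=a_0a_1\cdots a_m,\qquad b=b_0b_1\cdots b_m,\qquad c.
\]
Valuations at $a_1$ and $b_1$ show that any nonzero solution has $xyz\ne0$. The \emph{label} of a soluble extension consists of
\begin{itemize}
\item[(i)] the values of $\varphi$ on $T$;
\item[(ii)] the list $\varphi(\iota_{a_1}),\varphi(\iota_{b_1}),\dots,\varphi(\iota_{a_m}),\varphi(\iota_{b_m})$ of elements of $G$;
\item[(iii)] for each $p\mid M$ outside $S$, the restriction $\varphi|D_p$ up to conjugation by $Z$.
\end{itemize}
A \emph{grid} is an array of distinct primes $a_{ij},b_{ij}\in(U,2Y]$, where $1\le i\le m$ and $0\le j\le R$. A base \emph{fits} the grid if the lists $(a_{i,v_i},b_{i,v_i})_i$, for $v\in V$, are all soluble extensions of it and all have the same label.

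\section*{Lemma 4}
There is a constant $C$, independent of $R$, such that for every grid
\[
\sum_{\text{bases fitting the grid}}\frac{F^{R^m}}M\ll_R(\log B)^C.
\]

\section*{Proof}
We shall use twice the following fact. \emph{If $\rho$ is a continuous homomorphism from $\GG$ to a finite group, and $\rho(\GG_k)$ is nilpotent of exponent dividing $|G|$, then $\rho(\GG)$ is generated by $\rho(T)$ and the $\rho(\iota_p)$ with $p\notin S$.} Indeed $\rho$ is tame outside $S$. So the subgroup generated contains the image of an inertia group at every prime of $k$ outside $S$, as well as $\rho(T\cap\GG_k)$. By the definition of $k'$ these generate the abelianisation of $\rho(\GG_k)$, and by nilpotency they generate $\rho(\GG_k)$. Finally $\GG=T\GG_k$.

Let a base fit the grid, and let $\Phi=(\varphi_v)_{v\in V}:\GG\to\Pi^V$ collect the homomorphisms of its extensions. Embed $\Pi$ diagonally; it normalises $P$ and $P_0$. By (i), $\Phi(T)\subset\Pi$. For $p\notin S$, the element $\Phi(\iota_p)$ is as follows.
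\begin{itemize}
\item If $p\mid M$, it is a diagonal element of $G^V$, by (iii) and because $Z$ is central in $G$.
\item If $p=a_{ij}$ or $b_{ij}$, it is $g^E$ with $E=\{v_i=j\}$, by (ii) and Lemma 3. Here $g$ generates a conjugate of $\langle\sigma_0\rangle$ or $\langle\sigma_1\rangle$ respectively.
\item Otherwise it is $1$.
\end{itemize}
Hence $\Phi(\GG)\subset P\Pi$. Any conjugates of $\sigma_0$ and $\sigma_1$ generate the nilpotent group $G$, so $\Phi(\GG)$ contains $g^E$ for all $g\in G$ and all faces $E$ of codimension $1$. Taking commutators of $m$ such elements, one in each direction, we find that $\Phi(\GG)\supset Z^V$.

Now reduce $\Phi$ to $\psi:\GG\to P\Pi/P_0$, with image $\Gamma$. Since $P_0$ contains the diagonal copy of $G$, \emph{the homomorphism $\psi$ is unramified outside $S$ and the grid}. Apply the fact above to a pair $(\psi,\psi')$ arising from two bases. It shows that $\psi=\psi'$ if parts (i) and (ii) of the labels agree. So for the given grid only $O(1)$ homomorphisms $\psi$ occur. Each cuts out a field of degree $O_R(1)$, whose absolute discriminant $\Delta$ therefore satisfies $\log\Delta\ll_R\log Y$.

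Let $p\mid M$ and $p>W$. By (iii), $\Phi(D_p)$ is conjugate under $Z^V$ to a subgroup of $\Pi$. Thus $\psi(\mathrm{Frob}_p)$ is conjugate \emph{in $\Gamma$} to one of the $[k:\Q]$ elements $\tau$ of the image of $\Pi$, and $\chi(\tau)\equiv p\pmod n$. By Lemma 2 the group $Z^{V^*}$ embeds in $\Gamma$. The centraliser of $\tau$ in $\Gamma$ therefore has order at least $f(p)^{R^m}$, and its conjugacy class has density at most $f(p)^{-R^m}$.

Let $\mathcal P$ be the set of primes in $(W,B]$ whose Frobenius class contains such an element $\tau$. It depends only on $\psi$. Lagarias, Montgomery and Odlyzko (Invent.\ Math.\ 54, Theorem 1.4) proved that a class of density $\eta$ contains the Frobenius of $O(\eta x/\log x)$ primes up to $x$, provided that
\[
\log x\gg\log\Delta\,\log\log\Delta\,\log\log\log(e^{20}\Delta),
\]
both constants being absolute. This condition holds for $x\ge W$ once $B$ is large in terms of $R$. By partial summation, $\sum_{p\in\mathcal P}f(p)^{R^m}/p\ll L$, with a constant independent of $R$. The bases that give $\psi$ thus contribute at most
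\[
8\prod_{p\le B}\Bigl(1-\frac1p\Bigr)^{-3}\prod_{p\in\mathcal P}\Bigl(1+\frac{3f(p)^{R^m}}p\Bigr)\ll(\log B)^C.
\]
\QED

\section*{Remark}
Fix an $n$th root of $-1$ and of each prime $q$, and let $\kappa_q:\GG\to\mu_n$ be the Kummer cocycle of the latter. Take a base and an interval $(2^jU,2^{j+1}U]\subset(U,2Y]$. Divide the primes $q\nmid M$ of the interval into \emph{cells}, according to the restrictions $\kappa_q|D_p$ for all $p\mid M$ with $p>U$. These restrictions are unramified, so there are at most $n^{10L}$ cells. The ratio of two primes in one cell is an $n$th power in each of these fields $\Q_p$. A \emph{block} is the set of all lists $a_1,b_1,\dots,a_m,b_m$ whose entries lie in $2m$ prescribed cells.

\section*{Lemma 5}
Suppose that we are in one of the following cases.
\begin{enumerate}
\item $m=2$. Put $\nu(r)=d(r)/\gcd(2,n)$.
\item $n\ge5$ is prime and $m=n-1$. Put $\nu(r)=\prod_{j<m,\ r^j\equiv1\,(n)}|G_j/G_{j+1}|$.
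\end{enumerate}
Then the places, the groups $D_p$ and the set $T$ can be chosen so that the number of labels occurring in any block is
\[
\ll\prod_{p\mid M,\ p\le U}|\Pi|^2\prod_{p\mid M,\ p>U}\nu(p).
\]

\section*{Proof}
There are $O(1)$ possibilities for (i) and (ii); fix them. For $p\notin S$ the restriction $\varphi|D_p$ is tame, so it has at most $|\Pi|^2$ possibilities. Now let $p\mid M$ and $p>U$, and fix one $\varphi$ from the block. By Lemma 3(b), every other $\varphi'$ from the block equals $g\varphi g^{-1}$ on $D_p$ for some $g\in G$. We must show that at most $\nu(p)$ classes under $Z$ arise.

\section*{Case 1}
In a group of class two, $(\sigma_0\sigma_1)^n=\sigma_0^n\sigma_1^n[\sigma_1,\sigma_0]^{n(n-1)/2}$. So $G$ is the Heisenberg group modulo $n$ divided by the $\frac12n(n-1)$th powers of its centre, and $Z$ is cyclic of order $n/\gcd(2,n)$.

Choose the places so that $t^{1/n}$ and $(1-t)^{1/n}$ take the values $(x/z)(-a/c)^{1/n}$ and $(y/z)(-b/c)^{1/n}$, the roots being formed multiplicatively from the fixed ones. The Kummer cocycles of these values determine $\varphi$ modulo $Z$, and on $D_p$ they are the same throughout the block. Hence the image of $g$ in $G/Z\cong(\Z/n\Z)^2$ is fixed by Frobenius, and so is killed by $d=d(p)$.

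Let $\sigma$ generate $\varphi(I_p)$, a conjugate of $\langle\sigma_i\rangle$, and let $\sigma'=\sigma_j$ with $j\ne i$. Modulo $Z$ we can write $g=\sigma'^{\,sn/d}\sigma^{s'n/d}$. The element $\sigma^{n/d}$ commutes with $\varphi(D_p)$, because Frobenius raises $\sigma$ to the $p$th power. So the class of $\varphi'|D_p$ depends only on $s$ modulo $d$. If $n$ is even, then $d$ is even and $\sigma'^{\,n/2}$ is central in $G$. It is then central in $\Pi$, as $\chi$ takes odd values, and only $s$ modulo $d/2$ matters.

\section*{Case 2}
Here $G$ is an $n$-group. Its automorphisms that are trivial on $G/G_2$ form an $n$-group, so $[k:\Q(\mu_n)]$ is a power of $n$. Thus every $\varphi$ factors through the Galois group $\mathcal G$, over $\Q$, of the maximal pro-$n$ extension of $\Q(\mu_n)$.

By the Schur--Zassenhaus theorem, $\mathcal G$ has a cyclic subgroup $H$ that maps isomorphically onto $(\Z/n\Z)^\times$. By the same theorem we may choose each $D_p$, for $p\ne n$, so that its image in $\mathcal G$ contains the element $h_p\in H$ above $p$. Include lifts of the elements of $H$ in $T$. Then $\varphi'(h_p)=\varphi(h_p)$, so $g$ centralises $\varphi(h_p)$. This element acts on $G_j/G_{j+1}$ by $p^j$. Its centraliser in $G$ therefore has at most $\nu(p)$ elements modulo $Z$.\QED

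\section*{Theorem 1}
In either case of Lemma 5, and for any fixed $0<\theta\le1$,
\[
N_n(B)\ll B^3(\log B)^{\gamma-3+\varepsilon},\qquad
\gamma=\max\Bigl\{\Bigl\langle\frac{\nu^\theta}d\Bigr\rangle,\ 3\Bigl\langle\frac{(\nu/f)^\theta}d\Bigr\rangle\Bigr\}.
\]

\section*{Proof}
The triples with $p^2\mid abc$ for some $p>U$ are negligible in number. So are those with $\omega(abc)>10L$, since $e^{\omega(abc)}$ has mean $O((\log B)^6)$. Discard them. Call a triple \emph{admissible at $p$} if $p$ divides just one of $a,b,c$, and minus the ratio of the other two is an $n$th power modulo $p$. A remaining soluble triple is admissible at every $p>U$ dividing $abc$.

For each of $a,b,c$ consider its $m$th smallest prime factor above $U$, taken to be $\infty$ if there is none. By symmetry we may suppose that these are in nondecreasing order. Suppose first that the one belonging to $b$ is finite. It lies in $(\sqrt Y,Y]$ for one of $O(L)$ values $Y=U^{2^j}$, which we fix. Removing from $a$ and from $b$ their $m$ smallest prime factors above $U$ exhibits the triple as an extension of a base. In this base $b_0$ and $c$ each have fewer than $m$ prime factors in $(U,\sqrt Y]$.

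We consider only such bases, and only those choices of $2m$ intervals for which some list gives $|a|,|b|\le B$. Then all lists from these intervals give $|a|,|b|\le2^mB$. In total there are $O(B^3L^{2m})$ pairs of a base and a list.

\emph{Thin cells.} Call a cell thin if it holds less than the proportion $\eta=n^{-10L}(\log B)^{-4}$ of the primes of its interval. The thin cells together hold at most the proportion $(\log B)^{-4}$. So the blocks that use a thin cell contribute negligibly, and we discard them. Every other cell has at least $\sqrt U$ elements.

\emph{Exceptional bases.} Fix the $2m$ intervals. Call a base exceptional if, in one of its remaining blocks, the soluble extensions with some one label have density
\[
\delta>(\log B)^\varepsilon/F.
\]
Regard that block as a product of $m$ sets of pairs $(a_i,b_i)$, and draw $R+1$ pairs independently from each set. By $m$ applications of Jensen's inequality, as in Erd\H os's theorem on complete hypergraphs (Israel J.\ Math.\ 2), all $(R+1)^m$ resulting lists are soluble extensions with that label with probability at least $\delta^{(R+1)^m}$. A prime is repeated with probability $O_R(U^{-1/2})$, which is far smaller. So if an array $(a_{ij},b_{ij})$ is drawn from all the primes of the intervals, it is a grid fitted by the base with probability at least
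\[
\tfrac12\,\delta^{(R+1)^m}\eta^{2m(R+1)}\ \ge\ F^{-R^m}(\log B)^{\varepsilon R^m-O(R^{m-1})}.
\]
Here we used $m\ge2$ and the bounds $F,\ \eta^{-1}\le(\log B)^{O(1)}$. Averaging Lemma 4 over the arrays gives
\[
\sum_{\text{exceptional bases}}\frac1M\ll_R(\log B)^{C+O(R^{m-1})-\varepsilon R^m}.
\]
Fix $R$ so large that the exponent is below $-2m-3$. A base has $O(B^3/M)$ lists from the given intervals, and there are $O((\log B)^{2m})$ choices of intervals. Hence the exceptional bases contribute negligibly.

\emph{The other blocks.} By Lemma 5 and the inequality $\min(1,X)\le X^\theta$, the density of soluble extensions in any block still left is
\begin{equation}\label{dens}
\ll(\log B)^\varepsilon\prod_{\substack{p\mid M\\p\le U}}|\Pi|^2\prod_{\substack{p\mid M\\U<p\le W}}\nu(p)^\theta\prod_{\substack{p\mid M\\p>W}}\Bigl(\frac{\nu(p)}{f(p)}\Bigr)^\theta.
\end{equation}
If the block contains any soluble extension, then all its members are admissible at every $p\mid M$ with $p>U$, by the definition of the cells.

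Let $K$ be a large constant, and let square brackets denote $1$ or $0$ according as the condition in them holds or not. Put $w_p=1$ if $p\nmid abc$. If $p\mid abc$, put
\[
w_p=\begin{cases}
K,&p\le U\ \text{ or }\ \sqrt Y<p\le W,\\
\varepsilon+\nu(p)^\theta\,[\,p\mid a\text{, admissible at }p\,],&U<p\le\sqrt Y,\\
\varepsilon+(\nu(p)/f(p))^\theta\,[\,\text{admissible at }p\,],&p>W.
\end{cases}
\]
For every member of such a block, \eqref{dens} is $\ll(\log B)^\varepsilon\prod_pw_p$. To see this, compare the factors prime by prime. The comparison can fail only at the primes of the list and at the primes of $(U,\sqrt Y]$ dividing $b_0c$. There are at most $4m$ of these, and $w_p\ge\varepsilon$ at each.

A triple comes from $O(L^{2m})$ pairs of a base and a list. So the number of soluble triples left is $\ll L^{2m}(\log B)^\varepsilon\sum\prod_pw_p$, the sum being over $0<|a|,|b|,|c|\le2^mB$. For $U<p\le\sqrt Y$ and for $p>W$ we have respectively
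\[
\overline w_p=1+\frac{\nu(p)^\theta/d(p)-3+O(\varepsilon)}p,\qquad
\overline w_p=1+\frac{3(\nu(p)/f(p))^\theta/d(p)-3+O(\varepsilon)}p.
\]
The sum of $1/p$ over each of the ranges $p\le U$, $\sqrt Y<p\le W$ and $B_1<p\le B$ is $O(\log L)$. Lemma 1 and Mertens's theorem for progressions modulo $n$ now give the bound $B^3(\log B)^{\gamma-3+O(\varepsilon)}$.

There remains the case in which $b$ and $c$ both have fewer than $m$ prime factors above $U$. Use the second line of the definition of $w_p$ for all $p>U$. Since $\nu\ge1$, every soluble triple of this kind has $\prod_pw_p\gg1$, and Lemma 1 gives the same bound. As $\varepsilon$ is arbitrary, the theorem follows.\QED

\section*{Theorem 2}
For every $n\ge3$ there is $\delta_n>0$ such that
\[
\frac{N_n(B)}{N_n^{\rm loc}(B)}\ll(\log B)^{-\delta_n}.
\]
Thus almost all locally soluble equations $ax^n+by^n+cz^n=0$ violate the Hasse principle.

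\section*{Proof}
Take $m=2$. As $Z$ is cyclic of order $n/\gcd(2,n)$, we have $f(r)=\gcd(r^2-1,|Z|)$, and so
\[
\frac{\nu(r)}{f(r)}=\frac{\gcd(r-1,n)}{\gcd(2r^2-2,n)}.
\]
This is at most $1$ for every $r$. At $r=-1$ it equals $\gcd(2,n)/n$, which is less than $1$ because $n\ge3$. Hence the second term in $\gamma$ is less than $3\alpha$ for every $\theta>0$. With $\theta=\log2/\log n$, the first term is at most $n^\theta\alpha=2\alpha$. So $\gamma<3\alpha$, and we compare Theorem 1 with \eqref{loc}.\QED

\section*{Corollary 1}
Let $n$ be an odd prime, so that $\alpha=1-1/n$. With $m=2$ and $\theta=1$ we find $\gamma=\max(1,\,3-6/n)=3-6/n$. Therefore
\[
N_n(B)\ll B^3(\log B)^{-6/n+\varepsilon},\qquad\text{whereas}\qquad N_n^{\rm loc}(B)\asymp B^3(\log B)^{-3/n}.
\]
In particular, at most the proportion $(\log B)^{-1+\varepsilon}$ of the locally soluble diagonal plane cubics have a rational point.

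\section*{Corollary 2}
For biquadrates the same choice gives $\gamma=3/4$, while $\alpha=3/8$. Therefore
\[
N_4(B)\ll B^3(\log B)^{-9/4+\varepsilon},\qquad\text{whereas}\qquad N_4^{\rm loc}(B)\asymp B^3(\log B)^{-15/8}.
\]

\section*{Corollary 3}
For every $n\ge3$, infinitely many pairwise non-isomorphic curves \eqref{F} over $\Q$ violate the Hasse principle. This contains the conjecture studied by Kraus.

Indeed, suppose that $p\nmid n$ divides $abc$ exactly once. Inertia at $p$ then acts on the first cohomology of the curve through the automorphisms that multiply one coordinate by an $n$th root of unity. The quotient by these has genus $0$, so the action is nontrivial and the Jacobian has bad reduction at $p$. In finitely many isomorphism classes, $|abc|$ is therefore a bounded multiple of a powerful number, and there are only $O(B^{3/2+\varepsilon})$ such triples.

\section*{Theorem 3}
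For every $n\ge3$ we have $N_n(B)\ll B^3(\log B)^{-5/4}$. Moreover, there is an absolute constant $A$ such that
\[
N_n(B)\ll B^3(\log B)^{-2+A/\ell},
\]
where $\ell$ is the largest prime factor of $n$.

\section*{Proof}
If $n'\mid n$, then $N_n(B)\le N_{n'}(B)$. The exponents $3$ and $4$ are covered by Corollaries 1 and 2. So let $n=\ell\ge5$, and take $m=\ell-1$.

An $\ell$-group of class less than $\ell$ generated by elements of order $\ell$ has exponent $\ell$. Hence $G$ is the free group on two generators of exponent $\ell$ and class $\ell-1$. By Lazard's correspondence and Witt's formula, $|G_j/G_{j+1}|=\ell^{h_j}$ for $j\le m$, where
\[
h_j=\frac1j\sum_{i\mid j}\mu(i)2^{j/i}=2,\,1,\,2,\,3,\,6,\,9,\,18,\,30,\,56,\dots
\]
These values and the bounds $2^j-2^{j/2+1}\le jh_j\le2^j$ show that $h_{j+1}\ge h_j$ and $h_{j+2}\ge3h_j$ for $j\ge2$.

Since $r^m\equiv1\pmod\ell$, we have $f(r)=|Z|$ for all $r$. Choose $\theta$ with $|Z|^\theta=3$. The two terms in $\gamma$ are then equal, and
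\[
\gamma=\bigl\langle3^{x_e}/d\bigr\rangle,\qquad x_e=\frac1{h_m}\sum_{j<m,\ e\mid j}h_j,
\]
where $e$ is the order of $r$ modulo $\ell$.

For $e\ge2$ we have $d=1$, and summing a geometric series gives $x_e\le1/(3^{\lfloor e/2\rfloor}-1)\le\frac12$. For $e=1$ we have $d=\ell$. If $\ell=5$, then $x_1=5/3$. If $\ell\ge7$, then
\[
x_1\le\frac{2+\frac32(h_{m-1}+h_{m-2})}{h_m}\le2+\frac29.
\]
In all cases $3^{x_e}/d\le\sqrt3$. So $\gamma\le\sqrt3<7/4$, which gives the first bound. At most $e$ residues have order $e$, so also
\[
\gamma\le1+\frac1{\ell-1}\Bigl(1+\sum_{e\ge2,\ e\mid m}e\,(3^{x_e}-1)\Bigr)=1+O\Bigl(\frac1\ell\Bigr),
\]
with an absolute constant. This gives the second bound.\QED

\section*{Corollary}
As the prime $n$ grows, the exponent $3/n$ in the density $(\log B)^{-3/n}$ of the locally soluble equations tends to $0$. The density of the soluble equations is nevertheless $O((\log B)^{-2+A/n})$, with an exponent that tends to $2$.

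\end{document}
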